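\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sR}{\mathsf{R}^{\mathrm{pub}}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\KL}[2]{\mathrm{S}\left(#1\,\middle\|\,#2\right)}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{A strong direct product theorem for every problem\\ of linear communication complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that every two-party problem on $n$-bit inputs with randomized communication complexity $\Omega(n)$ satisfies an optimal strong direct product theorem. For every $k$, solving $k$ instances requires $\Omega(kn)$ bits, even with success probability $2^{-\Omega(k)}$. Results of this kind were known for particular functions, such as set-disjointness and $\mathsf{Tribes}$, and for problems to which a particular lower bound method applies. We assume nothing about the reason for the hardness. The main ingredient is a compression theorem: a protocol of internal information cost $I$ on $n$-bit inputs can be simulated with $O(n^{8/9}(I+1)^{1/9})$ bits, however long the protocol is. In particular, linear communication complexity implies linear information complexity.
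\end{abstract}

\section{Introduction}

The strong direct product conjecture says that if one instance of a problem needs $R$ bits of communication, then a protocol that spends much less than $kR$ bits on $k$ instances solves them all with probability only $2^{-\Omega(k)}$.

One way to prove such a statement is to go through a lower bound method. Jain and Yao~\cite{JY} proved a direct product theorem in terms of the smooth-rectangle bound of Jain and Klauck~\cite{JK}. Harsha and Jain~\cite{HJ} showed that this bound is tight for the $\mathsf{Tribes}$ function, which was already known to need $\Omega(n)$ bits~\cite{JKS}, and so obtained an optimal direct product theorem for it. An earlier example is Klauck's theorem for set-disjointness~\cite{Kla}. There are also direct product theorems in terms of information complexity~\cite{BW,Sur}. In each case one has to show that the method in question captures the hardness of the problem.

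The second way is to compress protocols to their information cost. This gives theorems for all problems, with a loss that grows with $k$. The scheme of Barak, Braverman, Chen and Rao~\cite{BBCR} loses about $\sqrt k$, both in the direct sum and in the direct product~\cite{BRWY}. Very recently, Gao, Yao and Zhou~\cite{GYZ} compressed protocols of length $C$ and information cost $I$ to $O(1+I\log(2+C/(1+I)))$ bits. This reduces the loss in the direct sum to $\log k$, which they show to be nearly optimal in general.

As $k$ grows these bounds say nothing about the cost per instance, which tends to the information complexity~\cite{BR}. For this limit, the best general lower bound we know of is $\Omega(\log R)$, from Braverman's $2^{O(I)}$ compression~\cite{Bra}. That bound is tight in terms of $R$ alone, by the examples of Ganor, Kol and Raz~\cite{GKR1,GKR2} and of Rao and Sinha~\cite{RS}. So the conjecture is false in general. In these examples, however, the communication is tiny compared with the input length. Many of the problems studied in this area are at the other extreme, where no protocol does much better than sending the input. We show that at this extreme the conjecture is true.

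\subsection{Our results}

Throughout, $f$ is a relation in which each player has at most $2^n$ possible inputs. This includes total and partial functions. We write $f^{(k)}$ for its $k$-wise direct product.

\begin{theorem}[direct product]\label{thm:dp}
For every $\eps\in(0,1)$ there is $c>0$ such that, for all $n$, $f$, $k$ and all input distributions $\mu$,
\[
\sD^{\mu^k}_{1-2^{-ck}}\big(f^{(k)}\big)\ \ge\ k\left(c\cdot\frac{\sD^\mu_\eps(f)^9}{n^8}-1\right).
\]
The same inequality holds with $\sR$ in place of $\sD^{\mu^k}$ and $\sD^\mu$.
\end{theorem}

\begin{corollary}[strong direct product for linear complexity]\label{cor:dp}
If $\sR_{1/3}(f)=\Omega(n)$, then $\sR_{1-2^{-\Omega(k)}}\big(f^{(k)}\big)=\Omega(kn)$, with constants independent of $k$ and $n$.
\end{corollary}

Thus the direct product theorem for $\mathsf{Tribes}$ follows from the statement of the lower bound in~\cite{JKS}, with no new analysis of the function. The same goes for constant-depth read-once formulas~\cite{JKR,LS}, the next case raised in~\cite{HJ}, and for any linear lower bound however it is proved. More generally, if $\sR_{1/3}(f)\ge n/t$ with $t\ll n^{1/9}$, the loss is $O(t^8)$ for every $k$.

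Theorem~\ref{thm:dp} rests on a compression scheme whose cost depends on the input length in place of the protocol length.

\begin{theorem}[compression]\label{thm:comp}
Let a protocol on $n$-bit inputs have internal information cost $I$ under a distribution $\mu$. For every $\delta\in(0,1)$, it can be simulated under $\mu$ to within statistical distance $\delta$ by a public-coin protocol with $O(\delta^{-4}n^{8/9}(I+1)^{1/9})$ bits of communication.
\end{theorem}

In particular, information cost $o(n)$ implies communication $o(n)$. Hence a problem has linear communication complexity if and only if it has linear information complexity (up to an arbitrarily small change in the error). We have not optimized the exponent $9$, and Theorem~\ref{thm:dp} says nothing about problems of complexity $o(n^{8/9})$.

\subsection{Our techniques}

As in~\cite{BBCR}, the players sample the transcript by rejection sampling against a public predictor. Each player privately places a \emph{mark} on the transcript whenever her own view has drifted a constant amount from the predictor. As long as one player has no mark, the other can pass $K$ of her marks at cost $O(K)$. There are two difficulties. There may be $\Theta(n)$ marks even if the information cost is small. And the position of a single mark may take $\Theta(n)$ bits to describe.

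One accounting device handles both. The players keep public weights on the possible inputs, as in weighted majority~\cite{LW}. When they learn that an input lies in a set of weight $2^{-B}$, they multiply its weight by about $2^B$. The total gain is $O(n)$. If the other player can \emph{guess} the set, it can be agreed upon with far fewer than $B$ bits, so all such updates together cost $o(n)$.

For the first difficulty, the players draw throw-away transcripts, which we call \emph{pilots}. If their views agree with each other but not with the predictor, a pilot gives a large gain at constant cost. So they can improve the predictor until every long run of marks contains a real disagreement between them, and disagreements are paid for by information.

For the second difficulty, a player does not announce the position of her mark. She announces an interval containing it. The players keep the transcript up to the start of this interval and redraw the rest, conditioned on what was announced. This is efficient unless the other player tends to have a mark in the same interval. Pilots now give a dichotomy. Either such coincidences persist in much shorter intervals, in which case they are guessable and give a large gain, or shortening the interval reduces the odds of a coincidence by a constant factor. The simulation is exact at this stage, which is why no logarithmic factors appear.

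Several ingredients come from earlier work. We send samples by hashing their index in a public list, following Braverman and Rao~\cite{BR}. Stopping times defined by the inputs that a player might have had appear in the work of Kol~\cite{Kol} and Sherstov~\cite{She}. The difficulty of hidden positions was faced by Braverman and Kol~\cite{BK} for external information. Like~\cite{GYZ}, we simulate exactly with ideal equality tests and remove the tests at the end. The reduction from many instances to one follows~\cite{Hol,BRWY}.

\section{Preliminaries}

\paragraph{Communication complexity:}
We use the standard two-party model, in which the transcript and the public coins determine the output. Every input has at least one valid output. $\sD^\mu_\eps(f)$ is the least worst-case cost of a deterministic protocol with error at most $\eps$ under $\mu$, so $\sD_\eps^\mu(f)\le2n$. $\sR_\eps(f)$ is the public-coin complexity with worst-case error $\eps$. By Yao's principle, $\sR_\eps(f)=\max_\mu\sD^\mu_\eps(f)$. The internal information cost of a protocol with transcript $\Pi$ and public coins $R$ is $\I(\Pi:X\mid YR)+\I(\Pi:Y\mid XR)$.

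\paragraph{Equality tests:}
An equality test tells both players, at unit cost and without error, whether two strings that they hold are equal. We use the following fact from~\cite{HR}, based on the noisy-tree argument of~\cite{FRPU}.

\begin{fact}\label{fact:eq}
A protocol that uses at most $q$ bits and equality tests can be simulated with error $\delta$ using $O(q+\log(1/\delta))$ bits and public coins.
\end{fact}
\begin{proof}
Fix the coins and attach a long chain to every leaf. In each step the players compare fresh $3$-bit hashes of the lists of all strings declared equal on the way to the current node. If the hashes differ, they move to the parent. Otherwise they execute the node, using a $3$-bit hash for a test. Consider the depth of the last correct ancestor minus the distance from it. This increases by one with probability at least $7/8$, and otherwise decreases by at most one. So it exceeds $q$ after $O(q+\log(1/\delta))$ steps, except with probability $\delta$.
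\end{proof}

\paragraph{Information theory:}
$\KL{p}{q}$ denotes relative entropy, and $\log$ is to base $2$. We use the chain rule and Pinsker's inequality. For two coins with biases $p,q\in[\frac13,\frac23]$, the relative entropy in nats lies between $2(p-q)^2$ and $\frac92(p-q)^2$. We also use correlated sampling~\cite{Hol}: players holding distributions at statistical distance $\theta$ can sample from them with public coins so that the samples differ with probability at most $2\theta$. We write $a\lesssim b$ if $a=O(b)$ with an absolute constant.

\section{Compression and direct product}

Fix a complete binary tree of finite depth, in which each internal node belongs to Alice or to Bob. A \emph{kernel} assigns to every internal node a probability in $[\frac13,\frac23]$ of moving to the right. It thus defines a random path from the root to a leaf. Alice holds a kernel $P$ and Bob a kernel $Q$, each from a public family of at most $2^n$ \emph{candidates}. Let $T$ be the kernel that equals $P$ at Alice's nodes and $Q$ at Bob's nodes. One should think of $P$ at Bob's nodes as Alice's prediction of his bit, and similarly for $Q$. For a path, put
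\[
\iota=\sum_{v\text{ on the path}}\big(P(v)-Q(v)\big)^2 .
\]
The following is our main lemma.

\begin{lemma}\label{lem:main}
There are constants $M_0$ and $C_0$ with the following property. For every integer $M\ge M_0$ there is a public-coin protocol with equality tests that halts almost surely and outputs a path with distribution exactly $T$. For all $P,Q$, all $I\ge1$ and all $\delta\in(0,1)$,
\[
\Pr\big[\text{\rm cost}>C_0\,\delta^{-3}(M^8I+n/M)\big]\ \le\ T[\iota>I]+\delta .
\]
\end{lemma}

We prove it in Section~\ref{sec:proof}. First we derive the theorems from it. For the direct product we need to compress distributions that are only close to being protocols.

Let $(X,Y,R,\Pi)$ have a joint distribution $q$, where $X$ and $Y$ take at most $2^n$ values each, and $\Pi$ is a string of fixed length whose positions belong alternately to Alice and Bob. Define
\begin{align*}
\mathrm{info}(q)&=\I(\Pi:X\mid YR)+\I(\Pi:Y\mid XR),\\
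\mathrm{defect}(q)&=\sum_{j\text{ Alice's}}\I(\Pi_j:Y\mid XR\,\Pi_{<j})+\sum_{j\text{ Bob's}}\I(\Pi_j:X\mid YR\,\Pi_{<j}).
\end{align*}

\begin{lemma}\label{lem:almost}
Suppose that $\mathrm{info}(q)\le I$ and $\mathrm{defect}(q)\le\gamma$. Give Alice $(X,R)$ and Bob $(Y,R)$. Using $O(\delta^{-4}n^{8/9}(I+1)^{1/9})$ bits, they can output a common string $\widehat\Pi$ such that $(X,Y,R,\widehat\Pi)$ is within distance $2\sqrt\gamma+4\delta$ of $q$.
\end{lemma}
\begin{proof}
Put $I'=(I+1)/\delta$. If $I'>n$, the players exchange their inputs. Assume that $I'\le n$.

Replace each bit of $\Pi$ by a block of $N$ copies, each flipped independently with probability $1/3$. The block belongs to the owner of the bit. This does not increase $\mathrm{info}$. As $N\to\infty$, majority decoding recovers $\Pi$ with probability tending to $1$. The defect tends to its old value, since the contribution of a block is the difference of two mutual informations of prefixes, and these converge. So we may work with the new string, at the price of an error $o(1)$.

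Given $R$, let $P(v)$ be the probability that the next bit is $1$ given $X$ and the prefix $v$. Define $Q(v)$ in the same way from $Y$. These are kernels. The relative entropy of $q$ with respect to the distribution in which $\Pi$ is drawn from $T$ equals the defect. So the two distributions are within distance $\sqrt\gamma+o(1)$.

Let $p(v)$ be the probability of a $1$ given $X$, $Y$, $R$ and $v$. Then $(P-Q)^2\le2(p-P)^2+2(p-Q)^2$. Pinsker's inequality and the chain rule give $\E_q\iota\le I$. Therefore $T[\iota>I']\le\delta+\sqrt\gamma+o(1)$ on average over $(X,Y,R)$.

Apply Lemma~\ref{lem:main} with $I'$ and $M=\max\{M_0,\lceil(n/I')^{1/9}\rceil\}$. Stop the protocol if it exceeds the cost bound, and remove the equality tests by Fact~\ref{fact:eq}. For large $N$ the errors add up to at most $2\sqrt\gamma+4\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Pad the protocol so that the players alternate, and let $R$ be its public coins. The defect of a protocol is $0$, so Lemma~\ref{lem:almost} applies with $\gamma=0$.
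\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
The statement for $\sR$ follows from the distributional one by Yao's principle. Put $D=\sD^\mu_\eps(f)$. Consider a deterministic protocol for $f^{(k)}$ with $C<k(cD^9/n^8-1)$ bits. Let $\Pi$ be its transcript, padded so that the players alternate. Let $p$ be the distribution of the inputs $(X,Y)\sim\mu^k$ together with $\Pi$. We must show that the success probability is below $2^{-ck}$.

If $k\le3$ and $c$ is small, then $C<D$, because $D\le2n$. So already the first instance is solved with probability less than $1-\eps$. Assume from now on that $k\ge4$.

Let $\gamma$ be a small constant depending on $\eps$. For $S\subseteq[k]$, let $\mathcal W_S$ be the event that the instances in $S$ are all solved. We show that if $|S|\le k/2$ and $p(\mathcal W_S)\ge2^{-\gamma k}$, then some $i\notin S$ is solved with probability at most $1-\eps/2$ given $\mathcal W_S$. Adding such coordinates one at a time then bounds the success probability by $\max\{2^{-\gamma k},(1-\eps/2)^{k/2}\}$, as required.

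Suppose there is no such $i$. Let $q=p(\cdot\mid\mathcal W_S)$, so that $\KL qp\le\gamma k$. Put $l=\lfloor(k-|S|)/2\rfloor\ge k/6$. Choose $u,v$ independently and uniformly from $\{0,\dots,l-1\}$. Partition $[k]\setminus S$ at random into $\{i\}$, $U$, $V$ and $O$, with $|U|=u$ and $|V|=v$. Define
\[
R=\big(i,\,U,\,V,\,X_{S\cup U\cup O},\,Y_{S\cup V\cup O}\big).
\]

Fix $U$, and order the coordinates outside $S\cup U$ at random. Then $i$ is at a uniformly random one of $l$ positions in this order, and $O$ consists of the coordinates before it. Apply the chain rule to the $X$'s in this order, conditioned on $X_{S\cup U}$ and $Y_{[k]\setminus U}$. Do this once without $\Pi$ and once also conditioning on $\Pi$, which has entropy at most $C$. We get
\begin{align}
\E_q\,\KL{q(X_i\mid Y_iR)}{\mu(\cdot\mid Y_i)}&\le\gamma k/l\le6\gamma,\label{eq:close}\\
\I_q(\Pi:X_i\mid Y_iR)\le\E_q\,\KL{q(X_i\mid Y_iR\,\Pi)}{\mu(\cdot\mid Y_i)}&\le6(C/k+\gamma).\label{eq:info}
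\end{align}
The same bounds hold with the players exchanged.

Next fix $V$, and order the coordinates outside $S\cup V$ at random. Under $p$, given $X_{[k]\setminus V}$, $Y_{S\cup V}$ and a prefix of the transcript, $X_V$ is independent of the remaining $Y$'s, by the rectangle property. So Alice's next bit is independent of them too. Hence
\[
\sum_{j\text{ Alice's}}\I_q\big(\Pi_j:Y\mid X_{[k]\setminus V}\,Y_{S\cup V}\,\Pi_{<j}\big)
\le\sum_j\E_q\,\KL{q(\Pi_j\mid X_{[k]\setminus V}Y\Pi_{<j})}{p(\Pi_j\mid X_{[k]\setminus V}Y\Pi_{<j})}\le\gamma k .
\]
Apply the chain rule to the $Y$'s in the chosen order, and argue in the same way for Bob. This shows that $(X_i,Y_i,R,\Pi)$ has defect at most $12\gamma$ under $q$.

Finally, $\KL{q(X_iY_i)}{\mu}\le2\gamma$. Together with~\eqref{eq:close}, this shows that $q(x_i,y_i,r)$ is within distance $O(\sqrt\gamma)$ of both $\mu(x_i,y_i)q(r\mid x_i)$ and $\mu(x_i,y_i)q(r\mid y_i)$. So players holding an input drawn from $\mu$ can produce $R$ by correlated sampling, with error $O(\sqrt\gamma)$. They then apply Lemma~\ref{lem:almost} with $\delta=\eps/20$, using~\eqref{eq:info}, and output the $i$th answer of the simulated transcript. The error is at most $\eps/2+\eps/5+O(\sqrt\gamma)\le\eps$. Thus $D=O_\eps\big(n^{8/9}(C/k+1)^{1/9}\big)$, which contradicts the bound on $C$ when $c$ is small.
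\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:proof}

Fix $P$ and $Q$. All probabilities are over the coins of the simulation. We compare nodes on a path by depth and also call them \emph{times}. For a kernel $W$, we write $W(\cdot\mid c)$ for the distribution of the path from node $c$ onwards. Put $k_0=10^4$, and let $M_0$ be sufficiently large.

The simulation has three levels. It is a sequence of \emph{phases}, each with its own public kernel $W$. A phase is a sequence of \emph{episodes}, each of which extends the output from one public node to a later one. An episode is a sequence of \emph{rounds}.

\subsection{Tools}

\begin{claim}[sending a path]\label{cl:send}
Suppose the sender holds a distribution $\nu\le\Lambda\cdot W(\cdot\mid c)$ on paths through $c$.
\begin{enumerate}
\item She can send a sample from $\nu$ at expected cost $O(1+\log\Lambda)$.
\item Suppose the receiver holds a set $A$ of paths. At cost $L+O(1)$, she can draw $\tau\sim\nu$ and attempt to send it, so that both players learn whether it arrived. Given any $\tau\in A$, the attempt fails with probability at most $\Lambda\,W(A\mid c)\,2^{-L}$.
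\end{enumerate}
\end{claim}
\begin{proof}
The sender applies rejection sampling to a public list of independent samples from $W(\cdot\mid c)$. The accepted index is geometric with mean $\Lambda$. In the first part she sends it. In the second part she sends an $L$-bit hash of it. The receiver takes the first index that has this hash and whose sample lies in $A$, and they verify it by an equality test. The rejected samples are independent of the accepted one, and on average at most $\Lambda W(A\mid c)$ of them lie in $A$.
\end{proof}

\paragraph{Weights:}
A \emph{weight system} of a player is a public probability distribution $w$ on her candidates, initially uniform. Suppose a public set $S$ with $w(S)\le2^{-B}$, where $B\ge2$, is known to contain her kernel. A \emph{boost of gain $B$} replaces $w$ by $\frac12(w+w(\cdot\mid S))$. This multiplies the weight of her kernel by at least $2^{B-1}$. So the gains in one system add up to at most $2n$.

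Each player has three systems, one each for comparisons, swaps and descents (defined below). Alice has a fourth for the predictor. The systems are never reset, so \emph{all gains together are $O(n)$}. We call an operation \emph{paid} if it earns a gain that is at least $\Omega(M)$ times its cost. All paid operations together cost $O(n/M)$.

A \emph{pilot} is a cheap random experiment that earns a boost if it succeeds. A \emph{batch} runs up to $M$ independent copies of a pilot and stops at the first success. It \emph{fails} if there is none. Call a failed batch \emph{unlucky} if the success probability of its pilot exceeded $2^{-17}$. A batch with such a pilot fails with probability at most $2^{-\Omega(M)}$ times the probability that it succeeds. So if $U$ is the sum of the gains that the unlucky batches would have earned, then
\begin{equation}\label{eq:U}
\E U\le2^{-\Omega(M)}n .
\end{equation}

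\paragraph{Marks:}
Consider an episode that starts at node $o$ with public kernel $W$. For $v$ below $o$, let $\alpha(v)$ be the product of the ratios $P/W$ of edge probabilities over Alice's edges from $o$ to $v$. Define $\beta(v)$ in the same way from $Q$ and Bob's edges. Then $T(v\mid o)=W(v\mid o)\alpha(v)\beta(v)$, and $\alpha,\beta$ are martingales under $W$.

Let $\Delta_A(u,v)$, $\Delta_B(u,v)$ and $\iota(u,v)$ be the sums of $(P-W)^2$, $(Q-W)^2$ and $(P-Q)^2$ over \emph{all} nodes in $[u,v)$. Put $\Delta=\Delta_A+\Delta_B$.

Alice's \emph{marks} are defined as follows. Put $\sigma_0=o$. Let $\sigma_{h+1}$ be the first internal node $v>\sigma_h$ with
\[
\alpha(v)/\alpha(\sigma_h)\notin(\tfrac12,2)\qquad\text{or}\qquad\Delta_A(\sigma_h,v)\ge1 .
\]
If there is no such node, $\sigma_{h+1}$ is the leaf, which is not counted as a mark. The marks of Bob, and of every candidate, are defined in the same way.

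One edge changes $\alpha$ by a factor of at most $2$. So if Alice has $j$ marks strictly between $u$ and $v$, then
\begin{equation}\label{eq:ratio}
8^{-j-1}\le\alpha(v)/\alpha(u)\le8^{j+1},\qquad\text{and if $j=0$ then }\Delta_A(u,v)\le2 .
\end{equation}
The \emph{excess} of a path is the maximum, over its nodes $v$, of the number of marks of both players in $(o,v]$ minus $200\Delta(o,v)$.

\begin{claim}\label{cl:marks}
Under $T$, given the path up to $\sigma_h$, the probability that $\sigma_{h+1}$ is a mark with $\Delta_A(\sigma_h,\sigma_{h+1})\le1/100$ is at most $1/4$. The same holds for Bob. The expected excess is at most $1$.
\end{claim}
\begin{proof}
An increment of $\ln\alpha$ has absolute value at most $3|P-W|$, and its mean lies between $0$ and $\frac92(P-W)^2$. Stop just before $\Delta_A$ would exceed $1/100$. By Kolmogorov's inequality, $\ln\alpha$ moves by $\ln2$ with probability at most $0.09/(\ln2-0.045)^2<1/4$. Consequently one player's contribution to the excess is dominated by the maximum of a $\pm1$ random walk that moves up with probability $1/4$. This maximum has mean $1/2$.
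\end{proof}

\paragraph{Cells:}
Fix a player, one of her weight systems, an index $h$ and a \emph{depth} $B$. On a given path, order her candidates by their times $\sigma_h$, breaking ties in a fixed way. In this order, give them consecutive subintervals of $[0,1]$ with lengths equal to their weights. \emph{Cell $i$} consists of the candidates whose left endpoint lies in $[i2^{-B},(i+1)2^{-B})$.

A cell \emph{opens} at the time of its first member and \emph{closes} at the time of its last member. The closing time is the first time at which the cumulative weight reaches $(i+1)2^{-B}$, so both are public stopping times. The \emph{range} of the cell is the interval (opening time, closing time]. The player's \emph{label} is the index of her cell, together with a bit saying whether she is its last member. The label is determined by the path up to her $\sigma_h$. We use three immediate properties.
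\begin{itemize}
\item If she is the last member, her label reveals $\sigma_h$ exactly.
\item The members other than the last have total weight less than $2^{-B}$.
\item The ranges of different cells are disjoint. If a time $s$ lies in the range of cell $i$, then $i=\lfloor2^BF(s)\rfloor$, where $F(s)$ is the weight of the candidates with $\sigma_h<s$.
\end{itemize}

Suppose the other player holds a time $s$. The \emph{match test} for $s$ checks whether her cell index equals $\lfloor2^BF(s)\rfloor$ and she is not last. It costs $O(1)$. It succeeds whenever she is not last and $s$ lies in the range of her cell. A successful test allows a boost of gain $B$.

A \emph{comparison} decides whether $s\le\sigma_h$ on a public path. The players repeat the match test at depth $M$ with the comparison weights, boosting after each success. When the test fails, she sends her label. Now either $\sigma_h$ is public or $s$ is outside the range of her cell, and in both cases the answer is known. The successful tests are paid, and the rest costs $O(M)$.

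\subsection{Episodes}

At any moment of an episode, one player is the \emph{driver} and the other is the \emph{follower}. We write formulas as if Alice were the driver. The \emph{state} consists of:
\begin{itemize}
\item a public index $h$, which singles out the driver's time $\sigma=\sigma_h$;
\item a public node $c$, the \emph{base}, and a public stopping time $e$, the \emph{end};
\item an event $\C$ on paths through $c$, which is known to the driver, is determined by the path up to $\sigma$, and implies $c\le\sigma\le e$.
\end{itemize}
The number of follower's marks up to $c$ will also be public. Let $s$ be his first mark after $c$, or the leaf if there is none, and put $E=\C\cap\{s>\sigma\}$. Initially Alice is the driver, $h=0$, $c=o$, $e$ is the leaf, and $\C$ is the certain event.

The players also hold a public path through $c$, the \emph{current sample}. By the \emph{history} we mean everything that has happened, with two exceptions. We leave out the current sample and the coins that produced it, until it is discarded. We also leave out the messages and weights used to compare times, and keep only the results specified below. (The comparison weights affect the cost and nothing else.) We maintain the following invariant.
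\begin{quote}
$(*)$\quad Given the history, the current sample up to time $\sigma$ is distributed as a path from $T(\cdot\mid c,E)$ up to time $\sigma$.
\end{quote}
There are three operations.

\paragraph{Try with budget $K$:}
Put $\sigma'=\sigma_{h+K}$. On paths through $c$, define
\[
\nu_K=\frac1g\,W(\cdot\mid c)\,\frac{\alpha(\sigma')}{\alpha(c)}\,1_\C,
\qquad
T_K=W(\cdot\mid c)\,\frac{\alpha(\sigma')}{\alpha(c)}\,\frac{\beta(s)}{\beta(c)},
\]
where $g$ normalizes $\nu_K$. Under $T_K$ the driver follows her kernel until $\sigma'$, the follower follows his until $s$, and afterwards each follows $W$. So $T_K$ agrees with $T(\cdot\mid c)$ up to time $\min(\sigma',s)$. Put $m=T_K(\C)$ and $t=T_K(E)=T(E\mid c)$. The numbers $g$, $m$ and $t$ do not depend on $K$, and by~\eqref{eq:ratio},
\begin{equation}\label{eq:gm}
t\le m,\qquad g/8\le m\le8g .
\end{equation}

If $g<2^{-K}$, the driver declines the try. Otherwise she sends a sample from $\nu_K$, and the players compare $s$ with $\sigma$ on it. If $s>\sigma$, the follower accepts with probability $\beta(s)/(8\beta(c))$. Thus a try that is not declined is accepted with probability $t/(8g)$, and an accepted path has distribution $T_K(\cdot\mid E)$.

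An accepted path replaces the current sample. One more comparison and two bits determine which of three outcomes holds, and only the outcome is added to the history.
\begin{itemize}
\item \emph{Exit}, if $e\le\min(\sigma',s)$. The episode ends at the node $e$.
\item \emph{Continue}, if $\sigma'<\min(s,e)$. The players replace $h$ by $h+K$ and $\C$ by $\C\cap\{\sigma'<e\}$.
\item \emph{Swap}, if $s<e$ and $s\le\sigma'$. They perform the third operation below.
\end{itemize}
The outcome is determined by the path up to $\min(\sigma',s)$, so $(*)$ is preserved.

\paragraph{Descent of depth $B$:}
The driver announces her label on the current sample, using her descent weights. If she is last, the episode ends at the node $\sigma$, which is now public. Otherwise $c$ becomes the later of $c$ and the opening time, $e$ becomes the earlier of $e$ and the closing time, and the label is added to $\C$. The descent weights will be a function of the history. So the label and the new base are determined by the history and the sample up to $\sigma$, and $(*)$ is preserved.

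\paragraph{Swap:}
By a binary search with $O(\log K)$ comparisons, the players find the number $k$ of the driver's marks in $(\sigma,s]$. Let $u=\sigma_{h+k}$. Now the roles are exchanged, and the old $s$ becomes the new $\sigma$.

For $j=1,2,\dots$ they run the match test for $u$ at depth $jM$, with the new driver's swap weights held fixed, until it fails. This happens at the latest when $2^{-jM}$ is below her weight, since she is then last. From now on $j$ denotes the index of the failed test. She announces her label at depth $jM$. This takes $M+1$ bits, because the previous test revealed the other bits of the index.

If she is last, the episode ends at $\sigma$. Otherwise $u$ is not in the range of her cell, and $u\le\sigma$, so the cell opens at or after $u$. The opening time becomes the new base $c$. The new $\C$ says that $\sigma$ precedes the old end and that she has the announced label. Then $e$ becomes the earlier of the old end and the closing time.

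We check $(*)$. The old event $E$, the times of the old driver's first $h+k$ marks, and the values $F(u)$ are determined by the path up to $u\le c$. Given the path up to $c$, what has been learned about the rest is therefore exactly that the new $\C$ holds and that the new follower has no mark in $(c,\sigma]$. This is the new event $E$.

If $j\ge2$, the last successful test allows a boost of gain $(j-1)M$. The boost depends on the current sample, so it is postponed until that sample is discarded, by replacement or at the end of the episode. This happens before the next swap. Thus the swap weights are always a function of the history, and the successful tests are paid.

\medskip
Each operation either redraws the sample from its conditional distribution, or reveals a function of a part of it that has this distribution. So $T(\cdot\mid c,E)$ is a martingale with respect to the history, where between episodes it means $T(\cdot\mid o)$. We show below that the simulation halts almost surely. It follows that \emph{given the history at any moment, the final output has distribution $T(\cdot\mid c,E)$.} In particular, the output has distribution $T$.

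\paragraph{Rounds:}
A round lasts until a try is accepted or the episode ends. The first round of an episode repeats tries with budget $M^2$. Each is accepted with probability $1/8$. Every later round has two parameters:
\begin{align*}
&\text{after a continue with budget $K$:}&&\kappa=2K,\quad d=1;\\
&\text{after a swap:}&&\kappa=d=M+\lceil2\log((k+2)(j+1))\rceil .
\end{align*}
Write $\sigma^+=\sigma_{h+k_0}$. The round consists of \emph{stages} $\ell=0,1,\dots$, with
\[
B_\ell=M^2(\kappa+\ell),\qquad D_\ell=d\,2^{\ell+3},\qquad K_\ell=4D_\ell B_\ell .
\]
Stage $\ell$ performs $D_\ell$ \emph{steps} and then up to $1000$ tries with budget $K_\ell$. A step runs batches of pilots until one batch fails, and then makes a descent of depth $B_\ell$.

In a pilot, the driver draws a fresh path from $\nu_{k_0}$. She attempts to send it by the second part of Claim~\ref{cl:send}, with $A=\{s\le e\}$ and $L=8(\kappa+\ell)$. If it arrives, the players run the match test for $s$ on it, at depth $B_\ell$ and with her descent weights. The pilot succeeds if the test does, and they then boost with gain $B_\ell$. Pilots do not involve the current sample.

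A batch costs $O(B_\ell/M)$, so successful batches are paid. The driver has at most $\kappa$ marks in $(c,\sigma^+]$: after a swap she has at most $k_0+1$, and a continue adds $K$ to a number that is at most $K$. By~\eqref{eq:ratio}, a try with budget $K$ therefore has $\nu_K\le2^{O(K)}W(\cdot\mid c)$. So, apart from paid operations, \emph{stage $\ell$ has expected cost $O(K_\ell)$}, including any swap that ends it. A try in a first round similarly costs $O(M^2)$.

\subsection{Analysis of a round}

Consider a round other than the first. Let $c_0$ be its initial base, and let $B^*$ be the total depth of its descents so far. For the current state, define
\begin{gather*}
b=T_{k_0}\big(\C\cap\{s\le\min(\sigma^+,e)\}\big),\qquad a=W(s\le e\mid c),\\
\rho=\frac bt,\qquad
\xi=\frac at\cdot\frac{\alpha(c_0)\beta(c_0)}{\alpha(c)\beta(c)},\qquad
\Phi=2^{-d}\rho+2^{-\kappa}\xi+\frac{2^{-\kappa-B^*}}t .
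\end{gather*}
If a descent ends the episode, we set $\rho=\Phi=0$. The number $\rho$ measures the odds that the follower has a mark too early. Since $\C\setminus E$ is contained in the event that defines $b$,
\begin{equation}\label{eq:m}
m\le t(1+\rho).
\end{equation}

\begin{claim}\label{cl:descent}
During a round, $\rho$ and $\Phi$ are supermartingales. Suppose that, just before a descent in stage $\ell$, we have $\Phi\le2^{4\ell+10}$ and the preceding batch was not unlucky. Then the new value $\rho'$ satisfies $\E\rho'\le(1+\rho)/1000$.
\end{claim}
\begin{proof}
Only descents change these quantities. The possible new states are indexed by a cell $i$ and a new base $c'$, and we denote their quantities by primes. By $(*)$, such a state occurs with probability $T(c'\mid c)\,t'/t$. For a fixed $i$, no path contains two of the nodes $c'$. Therefore
\[
\E[1/t']=\sum_{i,c'}T(c'\mid c)/t\le2^{B_\ell}/t .
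\]
The events ``the path passes through $c'$ and $c'<s\le e'$'' are disjoint, because the ranges of the cells are disjoint. They are contained in $\{s\le e\}$. So $\sum W(c'\mid c)\,a'\le a$. Since $T(c'\mid c)=W(c'\mid c)\,\alpha(c')\beta(c')/(\alpha(c)\beta(c))$, this gives $\E\xi'\le\xi$.

In the same way, $\E\rho'=T_{k_0}(\mathcal D)/t$, where $\mathcal D$ is the disjoint union of the events that define the numbers $b'$. The set $\mathcal D$ is contained in the event that defines $b$, so $\E\rho'\le\rho$.

Now assume that $\Phi\le2^{4\ell+10}$. By~\eqref{eq:ratio} and~\eqref{eq:gm}, $\nu_{k_0}\le\Lambda W(\cdot\mid c)$ with $\Lambda=8^{\kappa+2}/t$, and $a/t\le8^{\kappa+2}\xi$. Hence
\[
\Lambda a\le2^{6\kappa+12}\xi\le2^{7\kappa+4\ell+22}\le2^{L-1}.
\]
On every path of $\mathcal D$ we have $s\le e$, the driver is not last, and $s$ lies in the range of her cell. So a pilot that draws such a path succeeds with probability at least $1/2$. The success probability $\pi$ of a pilot therefore satisfies
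\[
\pi\ge\tfrac12\nu_{k_0}(\mathcal D)\ge\frac{T_{k_0}(\mathcal D)}{16g}\ge\frac{T_{k_0}(\mathcal D)}{128\,m}.
\]
With~\eqref{eq:m} this gives $\E\rho'\le128\pi(1+\rho)$. If the batch was not unlucky, then $\pi\le2^{-17}$.
\end{proof}

Define, at the start of the round,
\[
\lambda=\max\{1,\ 2^{-d}\rho,\ 2^{-\kappa}/t\}.
\]
Then initially $\Phi\le3\lambda$. Call a swap \emph{short} if $s\le\sigma^+$ on the accepted path. Let $U'$ be the part of $U$ that arises in this round.

\begin{claim}\label{cl:round}
Given the history at the start of the round:
\begin{enumerate}
\item the expected sum of $K_\ell$ over the stages that are begun is $O\big(d\kappa M^2\sqrt\lambda+\E U'\big)$;
\item the round ends in a short swap with probability at most $1/6+\lambda/250+3\,\E U'$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $p_\ell$ be the probability that stage $\ell$ is begun, and let $N_\ell$ be the number of its unlucky batches. Call stage $\ell$ \emph{regular} if $\Phi\le2^{4\ell+10}$ from the start of the round until its steps are over. By the maximal inequality for nonnegative supermartingales, regularity fails with probability at most $3\lambda2^{-4\ell-10}$.

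Call a step of stage $\ell$ \emph{contracting} if the hypothesis of Claim~\ref{cl:descent} holds at its descent. Condition on the start of the stage, and suppose that $\rho\le2^{d+4\ell+10}$ there, as regularity requires. Let $\rho^{(z)}$ be the value of $\rho$ after the $z$th contracting step, or $0$ if there is no such step. By Claim~\ref{cl:descent} and optional stopping, $\E\rho^{(z)}\le(1+\E\rho^{(z-1)})/1000$. For $z=D_\ell/2$ this gives
\[
\E\rho^{(z)}\le1000^{-z}\,2^{d+4\ell+10}+1/999\le2^{-28}+1/999 .
\]
So the probability that at least half the steps are contracting and yet $\rho>1/10$ after the last step is at most $1/20$.

Let $y_\ell$ be the probability that stage $\ell$ reaches its tries and either is irregular or has $\rho>1/10$. In a regular stage with $N_\ell\le D_\ell/2$, at least half the steps are contracting. Hence
\[
y_\ell\le\min\{1,3\lambda2^{-4\ell-10}\}+2\,\E N_\ell/D_\ell+p_\ell/20 .
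\]

Suppose instead that the stage is regular and $\rho\le1/10$. Since $B^*\le K_\ell/2$, we have $1/g\le8/t\le2^{B^*+\kappa+4\ell+13}\le2^{K_\ell}$. So the driver does not decline. By~\eqref{eq:gm} and~\eqref{eq:m}, each try is accepted with probability at least $1/71$. All $1000$ tries fail with probability less than $1/20$. Therefore
\begin{equation}\label{eq:rec}
p_{\ell+1}\le y_\ell+p_\ell/20\le p_\ell/10+\min\{1,3\lambda2^{-4\ell-10}\}+2\,\E N_\ell/D_\ell .
\end{equation}
Multiply by $K_{\ell+1}\le3K_\ell$ and sum over $\ell$. Since $U'=\sum N_\ell B_\ell$, we obtain
\[
\sum_\ell K_\ell p_\ell\lesssim K_0+\sum_\ell K_\ell\sqrt\lambda\,4^{-\ell}+\E U'\lesssim d\kappa M^2\sqrt\lambda+\E U' .
\]
This is the first part.

An accepted path gives a short swap with probability at most $b/t=\rho$. So the probability in the second part is at most $1/10+\sum y_\ell$. Put $\theta=\lambda/300+2\,\E U'$. Summing~\eqref{eq:rec} gives $\sum p_\ell\le\frac{10}9(1+\theta)$. Hence $\sum y_\ell\le\theta+\frac1{18}(1+\theta)$, and the second part follows.
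\end{proof}

In particular, every round ends almost surely. Every round either ends the episode or passes a new mark, and the tree is finite. So the simulation halts almost surely.

It remains to control $\lambda$. It can be large, but only in rounds that are correspondingly unlikely to occur.

\begin{claim}\label{cl:lambda}
Let $\lambda'$ be the value of $\lambda$ for the next round.
\begin{enumerate}
\item For each try, given the history, $\E\big[\lambda'\cdot1\{\text{it is accepted with outcome continue}\}\big]\le1$.
\item Given that a try is accepted, $\E\big[(\lambda'-1)\cdot1\{\text{it leads to a swap that begins a round}\}\big]\le1$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $t'$ be the value of $t$ in the new state.

After a continue, the base is unchanged and $\C$ has shrunk. So the new $\rho$ is at most $m/t'$. The try was not declined, so $1/t'\le8\cdot2^K\,m/t'$. As $\kappa=2K$, it follows that $\lambda'\le m/t'$. The try is accepted with this outcome with probability $t'/(8g)$. The product is $m/(8g)\le1$.

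After a swap we have $d=\kappa$ and $\rho\le1/t'$, so $\lambda'-1\le2^{-\kappa}/t'$. Let the \emph{type} of the swap consist of $k$, $j$ and the last $M$ bits of the cell index. The type and the path up to $u$ determine the whole cell index, and the new base $c'$ is the opening time of that cell. So, for a fixed type, no path contains two possible values of $c'$.

The node $c'$ is at or after the old $\sigma$, and beyond the old $\sigma$ the path is unconditioned. So a given type and base occur with probability $t'$ times the probability that a path from $T(\cdot\mid c,E)$ passes through $c'$. The expectation is therefore at most
\[
\sum_{\text{types}}2^{-\kappa}\le\sum_{k\ge0,\ j\ge1}\big((k+2)(j+1)\big)^{-2}<1.\qedhere
\]
\end{proof}

\subsection{Phases}

We now choose the public kernel. Suppose a phase starts at node $o$, and let $w$ be Alice's predictor weights. For each of her candidates $P'$, let $r_{P'}(v)$ be the likelihood ratio $P'(v\mid o)/W(v\mid o)$, \emph{frozen} at the first time it reaches $2^{M^2}$. Define $W$ from the top down. At node $v$, it is the average of the values $P'(v)$ over the unfrozen candidates, with weights $w(P')\,r_{P'}(v)$. If all candidates are frozen, it is $1/2$.

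By induction, $\sum_{P'}w(P')\,r_{P'}(v)=1$ at every node. So on every path, the frozen candidates have total weight at most $2^{-M^2}$.

In a \emph{predictor pilot}, Alice draws a path from $r_P\cdot W(\cdot\mid o)$. That is, she follows $P$ until she is frozen, and then follows $W$. She attempts to send the path by Claim~\ref{cl:send} with $L=3$. Bob's set $A$ consists of the paths on which the ratio $Q(v\mid o)/W(v\mid o)$ reaches $2^{M^2-1}$ somewhere. The pilot succeeds if the path arrives and Alice is frozen on it. In that case the players boost with gain $M^2$ and recompute $W$. A batch costs $O(M)$, so successful batches are paid.

A phase runs such batches until one fails. It then runs $2400M^2$ episodes with the resulting $W$, stopping early if a leaf is reached.

\begin{claim}\label{cl:phase}
The expected number of phases that start at a node $o$ with $\iota(\mathrm{root},o)\le I$ is $O(I)+2^{-\Omega(M)}n$.
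\end{claim}
\begin{proof}
Let $\delta_0$ be a small absolute constant. Let $\mathcal G$ be the event that the path from $o$ contains a node $v$ with $\iota(o,v)\le\delta_0$ and $\Delta_A(o,v)\ge2M^2$. We first show that if $T(\mathcal G\mid o)\ge1/2$, then a pilot succeeds with probability at least $1/8$.

Stop the path when $\Delta_A$ reaches $2M^2$, or just before $\iota$ would exceed $\delta_0$. For small $\delta_0$, the stopped paths under $T$ and $Q$ are each within distance $1/20$ of the stopped path under $P$, by Pinsker's inequality. Under $P$, the process
\[
\sqrt{W(v\mid o)/P(v\mid o)}\;e^{\Delta_A(o,v)/2}
\]
is a supermartingale. So the $P$-probability that $\Delta_A$ reaches $2M^2$ while Alice is unfrozen is at most $2^{M^2/2}e^{-M^2}\le1/20$. Thus, with $P$-probability at least $0.4$, she is frozen by the time we stop. The $P$-probability that this happens at a node $v$ with $Q(v\mid o)<P(v\mid o)/2$ is at most $1/10$.

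So with probability at least $1/4$, the pilot's path freezes Alice and lies in $A$. We may take $\Lambda=2^{M^2+1}$, and $W(A\mid o)\le2^{1-M^2}$. Hence such a path arrives with probability at least $1/2$, as claimed.

By~\eqref{eq:U}, the expected number of phases whose final $W$ has $T(\mathcal G\mid o)\ge1/2$ is therefore at most $2^{-\Omega(M)}n$.

Consider any other phase. An episode ends at a leaf, or at or after the first mark of one of the players. By Claim~\ref{cl:marks}, with probability at least $1/2$ it reaches a leaf or adds more than $1/100$ to $\Delta$. So with probability at least $3/4$, the phase reaches a leaf or has $\Delta\ge6M^2+1$. Since $\Delta\le3\Delta_A+2\iota$, in the latter case either $\mathcal G$ holds or the phase has $\iota>\delta_0$. Hence, with probability at least $1/4$, the phase reaches a leaf or has $\iota>\delta_0$. Among the phases that we are counting, this can happen at most $I/\delta_0+2$ times.
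\end{proof}

\subsection{The total cost}

By Claim~\ref{cl:phase} and Markov's inequality, there is an integer $G\lesssim(I+2^{-\Omega(M)}n)/\delta$ such that, except with probability $\delta/4$, either the output has $\iota>I$ or there are at most $G$ phases. The first $G$ phases contain at most $r^*=2400M^2G$ episodes. Let $\Xi$ be the sum of the excesses of the output path with respect to these episodes. By Claim~\ref{cl:marks}, $\Xi\le Z:=4r^*/\delta$ except with probability $\delta/4$.

At the start of any round, let $r_1$, $r_2$ and $r_3$ count the rounds begun so far, including this one, that are first rounds, follow a swap, and follow a continue, respectively. Let $H$ be the number of marks recorded so far. A continue records $K$ marks, and a swap that begins a round records $k+1$.

The recorded order of the marks holds on the output path. So the part of each episode up to its last recorded mark is divided by the swaps into intervals, with the same follower throughout each interval and none of his marks inside it. There are at most $r_1+r_2$ intervals in all. By~\eqref{eq:ratio}, the follower contributes at most $2$ to $\Delta$ on each interval. The driver then contributes at most $4$ plus twice the value of $\iota$ on the interval. Hence, if $\iota\le I$ and $\Xi\le Z$, every round in the first $G$ phases starts with
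\begin{equation}\label{eq:cap}
H\le400I+1200(r_1+r_2)+Z .
\end{equation}

Call a round \emph{counted} if it is in the first $G$ phases and~\eqref{eq:cap} holds at its start and at the start of every earlier round. This is determined by the history at its start. Except with probability $T[\iota>I]+\delta/2$, there are at most $G$ phases and all rounds are counted. From now on, $r_1,r_2,r_3$ and $H$ refer to the last counted round.

\paragraph{The number of rounds:}
We have $r_1\le r^*$ and $r_3\le H/k_0$. A swap that is not short records at least $k_0$ marks. Classify each counted round that follows a swap by the round before it. This gives
\[
r_2\le r^*+2H/k_0+r_{\rm short},
\]
where $r_{\rm short}$ is the number of counted rounds that follow a swap and end in a short swap. By the second parts of Claims~\ref{cl:round} and~\ref{cl:lambda},
\[
\E r_{\rm short}\le\tfrac16\,\E r_2+\tfrac1{250}\,\E[r_1+2r_2+r_3]+3\,\E U .
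\]
Substitute~\eqref{eq:cap} and $k_0=10^4$. The total coefficient of $\E r_2$ on the right is then less than $1/2$, and $r_2$ is bounded because the tree is finite. So
\begin{equation}\label{eq:counts}
\E[r_1+r_2+r_3+H]\lesssim I+Z+\E U .
\end{equation}

\paragraph{The cost of the rounds:}
Let $X$ be the sum of $K_\ell$ over all stages of counted rounds, plus $M^2$ for each try in a counted first round. Its expectation is finite by Claims~\ref{cl:round} and~\ref{cl:lambda}. First rounds contribute $O(M^2r^*)$. For the other rounds we apply the first part of Claim~\ref{cl:round}, whose terms $\E U'$ add up to at most $\E U$.

For a round that follows a swap, the main term is
\[
\kappa^2M^2\sqrt\lambda\le M^2(\kappa^4+\lambda)\lesssim M^6+M^2k+(j-1)+M^2\lambda .
\]
The numbers $k$ add up to at most $H$. The numbers $j-1$ add up to $O(n/M)$, since $(j-1)M$ is a gain. By Claim~\ref{cl:lambda}, the expected sum of the $\lambda$'s is $O(\E[r_1+r_2+r_3])$.

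For a round that follows a continue with budget $K$, the main term is
\[
2KM^2\sqrt\lambda\le2M^5K+2K\lambda/M .
\]
These budgets add up to at most $H$. By Claim~\ref{cl:lambda}, the expected sum of the products $K\lambda$ is at most the expected total budget of all tries in counted rounds. This is at most $1000\,\E X$.

Together with~\eqref{eq:counts}, these bounds give
\[
\E X\lesssim M^6(I+Z+\E U)+n/M+\E X/M .
\]
For $M\ge M_0$ the last term can be absorbed on the left. By~\eqref{eq:U} and the choice of $Z$, we get $\E X\lesssim\delta^{-2}(M^8I+n/M)$.

The unpaid operations in counted rounds have expected cost $O(\E X)$. The failed predictor batches of the first $G$ phases cost $O(MG)$. All paid operations cost $O(n/M)$. By Markov's inequality, the sum of these costs is $O(\delta^{-3}(M^8I+n/M))$ except with probability $\delta/2$. This proves Lemma~\ref{lem:main}.\qed

\end{document}
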